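\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Resonances and spectral geometry]{Resonances and the spectral geometry of negatively curved surfaces of infinite area}
\author{Claude}
\date{Autonomous unpublished manuscript}

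\begin{abstract}
We consider surfaces of infinite area formed by attaching hyperbolic funnels and cusps to a compact piece of variable negative curvature. We show that two such surfaces have the same resonances if and only if they are related by Sunada's construction, and that it suffices for the resonances to agree in some left half-plane. As an application, these resonances determine the metric up to finitely many possibilities. This extends a theorem of Borthwick, Judge and Perry from constant to variable curvature.
\end{abstract}

\maketitle

\section{Introduction}

A geometrically finite hyperbolic surface $X$ with Euler characteristic $\chi<0$ splits into a compact piece, cusps, and funnels:
\begin{equation}\label{decomp}
X=Z\sqcup(C_1\sqcup\dots\sqcup C_{n_C})\sqcup(F_1\sqcup\dots\sqcup F_{n_F}).
\end{equation}
A cusp is $(\bbR/\bbZ)_x\times[y_0,\infty)_y$ with the metric $y^{-2}(dx^2+dy^2)$. A funnel is $[0,\infty)_r\times(\bbR/\ell_j\bbZ)_\theta$ with the metric $dr^2+\cosh^2r\,d\theta^2$, attached to $Z$ along the closed geodesic $r=0$. In this paper we keep the ends and let the metric on $Z$ vary. Call a smooth, connected, oriented Riemannian surface \emph{admissible} if it has the form (\ref{decomp}) with $n_F\ge1$, where $Z$ is a compact surface of negative curvature.

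The resolvent $R_X(s)=(\Delta_X-s(1-s))^{-1}$ of such a surface continues meromorphically to $\bbC$ \cite{GZ95,GZ97}. Its poles, counted with multiplicity, form the resonance set $\calR_X$. When the curvature is $-1$, Borthwick, Judge and Perry \cite{BJP} expressed the divisor of Selberg's zeta function in terms of $\calR_X$. (See \cite{DP} for orbifolds and unitary twists.) They deduced that the length spectrum, and hence $\calR_X$, determines $X$ up to finitely many possibilities among hyperbolic surfaces.

Some ambiguity is unavoidable. We say that $X$ and $X'$ form a \emph{Sunada pair} if, up to isometry, $X=\Gamma\backslash\tilde X$ and $X'=\Gamma'\backslash\tilde X$, where $\Gamma$ and $\Gamma'$ have finite index in a group $\Gamma_0$ of isometries of $\tilde X$ and the representations $\bbC[\Gamma\backslash\Gamma_0]$ and $\bbC[\Gamma'\backslash\Gamma_0]$ are isomorphic. Such surfaces have the same resonances and need not be isometric \cite{Sunada,Berard92,GZ97,BD}. Our main result is that there is no other ambiguity.

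\begin{theorem}\label{main}
For admissible surfaces $X$ and $X'$ the following are equivalent.
\begin{enumerate}
\item[(a)] For some $R$, the sets $\calR_X$ and $\calR_{X'}$ agree, with multiplicities, in $\re s<-R$.
\item[(b)] $\calR_X=\calR_{X'}$, with multiplicities.
\item[(c)] $X$ and $X'$ form a Sunada pair.
\end{enumerate}
In (c) one may take $\Gamma_0=\Isom(\Omega)$, where $\Omega\subset\tilde X$ is the universal cover of the convex core of $X$.
\end{theorem}

No relation between the topologies or the ends of the two surfaces is assumed, and there is no genericity hypothesis.

\begin{corollary}\label{finite}
Among admissible surfaces, the resonances in any left half-plane determine $X=\Gamma\backslash\tilde X$ up to finitely many isometry classes, whose number is bounded in terms of $\chi(X)$. They determine $X$ uniquely if $\Gamma$ is normal in $\Isom(\Omega)$.
\end{corollary}

For example, suppose that the curvature attains its minimum at a single point of $X$, and that no nontrivial germ of an isometry fixes this point. Then $\Isom(\Omega)=\Gamma$, and $X$ is determined uniquely. By \cite[Corollary 1.2]{BJP}, the length spectrum of a hyperbolic surface leaves finitely many choices for $\calR_X$, so Corollary \ref{finite} contains the finiteness theorem \cite[Theorem 1.3]{BJP}.

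In variable curvature, the earlier results known to us assert the compactness of isoresonant sets of metrics. They are due to Borthwick, Judge and Perry \cite{BJP03} and to Borthwick and Perry \cite{BP}. S\'a Barreto \cite{SaB} recovers an asymptotically hyperbolic metric from much more data, the whole scattering operator at all energies. For closed manifolds, Guillemin and Kazhdan \cite{GK} excluded isospectral deformations of negatively curved surfaces, and Pesce \cite{Pesce} proved a generic converse to Sunada's theorem for quotients of a given manifold. Our proof needs negative curvature on both surfaces, and it needs the funnels to be hyperbolic up to their closed geodesics. We do not know whether either hypothesis can be dropped.

As in \cite{BJP}, we start from the factorization of the relative scattering determinant due to Guillop\'e and Zworski. In \S\ref{scatt} we rewrite this determinant on the boundary $B$ of the convex core, where it becomes a power series in $\cos\pi s$ with coefficients of slow growth. In \S\ref{det}, Carlson's theorem lets us treat $\cos\pi s$ as an independent variable. Alternating this step with a functional equation, we find that the resonances determine the traces of the powers of the Green's function on $B$ composed with any even Fourier multiplier. In \S\ref{trace} we extract from these traces information about billiard paths in the core which jump along $B$ between reflections. In \S\ref{rigid} we use it to match the Liouville currents of the doubled cores, and conclude by the argument of Otal \cite{Otal}.

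\section{Chords and model problems}

Let $X=\Gamma\backslash\tilde X$ be admissible. The convex core $X_0$ is $X$ with the open funnels removed. We orient $B=\partial X_0$ as a boundary, and write $\theta+u$ for the point at signed distance $u$ from $\theta$ along $B$. The boundary components of $\Omega$ will be called \emph{lines}. Distinct lines are at distance at least some $d_0>0$.

A \emph{chord} is an oriented geodesic segment from one line to another, or its image in $X$. Its initial and terminal \emph{slopes} $\eta,\eta'\in(-1,1)$ are the components of its unit tangent along the two lines. If its endpoints are $\theta,\theta'$, we call $(\theta,\eta)$ and $(\theta',\eta')$ its initial and terminal \emph{vectors}. Either vector determines the chord. For any geodesic segment, $J$ denotes the final length of the normal Jacobi field with initial value $0$ and unit initial derivative.

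\begin{lemma}\label{chords}
Let $\beta\ne\alpha$ be lines and $\delta(\theta,\theta')$ the distance function on $\beta\times\alpha$. Then $\delta$ is proper, $\Hess\delta$ is positive definite, and
\[
\kappa=\partial_\theta\partial_{\theta'}\delta/\det\Hess\delta>0.
\]
For each $(\eta,\eta')\in(-1,1)^2$ there is exactly one chord $\sigma(\beta,\alpha;\eta,\eta')$ from $\beta$ to $\alpha$ with these slopes, and it depends smoothly on them. Only finitely many chords in $X$ have a given \emph{label} $(\eta,\eta',\kappa)$.
\end{lemma}

\begin{proof}
The curvature is at most some $-k_0^2<0$. The first variation formula gives $\nabla\delta=(-\eta,\eta')$. With $c=\sqrt{1-\eta^2}$ and $c'=\sqrt{1-\eta'^2}$, the second gives
\[
\Hess\delta=\begin{pmatrix}Uc^2&cc'/J\\cc'/J&U'c'^2\end{pmatrix}.
\]
Here $U,U'\ge k_0$ are the curvatures, at each endpoint, of the circle centered at the other. The off-diagonal sign is positive because the two lines point to opposite sides of the chord. The matrix represents the index form on Jacobi fields, so it is positive definite. Comparison with curvature $-k_0^2$ gives $\delta\ge|\theta|+|\theta'|-C$ in arclength coordinates. Hence $\nabla\delta$ is a diffeomorphism onto $(-1,1)^2$.

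Finally, $1/\kappa=cc'(JUU'-1/J)$ and $J\ge\delta$, so the label bounds the length of a chord. As $B$ is compact, only finitely many $\Gamma$-orbits of pairs of lines lie within a given distance.
\end{proof}

The initial vectors of chords from $\beta$ to $\alpha$ form an open set. So in a connected family of chords from $\beta$ whose initial vectors vary continuously, the terminal line is constant.

Let $\xi=-i\,d/d\theta$ on $L^2(B)$, with eigenvalues $2\pi k/\ell_j$. We identify functions of $\xi$ with Fourier multipliers, and set
\[
q=1/\cosh\pi\xi,\qquad v=v(s)=q\cos\pi s.
\]
In a funnel, let $w_s(r)e^{i\xi\theta}$ be the solution of $\Delta u=s(1-s)u$ for which $(\cosh r)^sw_s$ is a power series in $\cosh^{-2}r$ with constant term $1$. Put $N(s)=-\partial_rw_s(0)/w_s(0)$. The next lemma is proved in Appendix \ref{special}.

\begin{lemma}\label{funnel}
We have $(1-v)N(1-s)=(1+v)N(s)$. Moreover $N(s)>0$ for $s>0$, and $|N(s)|\le C(|s|+|\xi|)$ for $\re s\ge2$.
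\end{lemma}

Let $G_X(s)h$ be the restriction of $R_X(s)(h\delta_B)$ to $B$, where $\delta_B$ is arclength measure. Then $G_X(s)$ is a meromorphic family of bounded operators on $L^2(B)$. For the hyperbolic cylinders obtained by doubling the funnels, the corresponding operator is $(2N(s))^{-1}$, because the normal derivative of $R(s)(h\delta_B)$ drops by $h$ across $B$. We define
\[
K_X(s)=G_X(s)-(2N(s))^{-1}.
\]

Let $W(t;z,z')$ be the kernel on $\tilde X$ of $\sin(t\sqrt{\Delta-1/4})/\sqrt{\Delta-1/4}$ for $t>0$, extended by zero. It vanishes for $t<d=d(z,z')$. Since there are no conjugate points, Hadamard's expansion $W\sim\sum_kU_k(z,z')(t^2-d^2)_+^{k-1/2}$ holds globally, with remainders of arbitrarily high smoothness \cite{Berard77}, \cite[\S17.4]{Ho}. The $U_k$ are smooth and depend only on the Taylor series of the metric along the geodesic from $z$ to $z'$. In particular, for $z\ne z'$,
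\begin{equation}\label{hadamard}
W=(t-d)_+^{-1/2}\,a(t;z,z'),\qquad a(d;z,z')=(8\pi^2J)^{-1/2},
\end{equation}
with $a$ smooth on $t\ge d$.

\begin{lemma}\label{wave}
For $\re s\ge2$ we have $\|K_X(s)\|\le C|s|^2$ and $K_X(s)=\int e^{-(s-1/2)t}\calW(t)\,dt$. The operator-valued distribution $\calW$ has kernel
\begin{equation}\label{wsum}
\calW(t;z,z')=\calW_0(t;z,z')+\sum_{\tilde z'}W(t;\tilde z,\tilde z').
\end{equation}
Here $\calW_0$ is smooth and vanishes for $t\le0$, $\tilde z$ is a lift of $z$, and $\tilde z'$ runs over the lifts of $z'$ not on the line through $\tilde z$. As $s\to+\infty$, $\|K_X(s)\|=O(s^{-\infty})$.
\end{lemma}

\begin{proof}
For $\re s\ge2$ the distance from $s(1-s)$ to $[0,\infty)$ is at least $1$. The spectral theorem gives
\begin{equation}\label{resbound}
\|R_X(s)\|_{H^{-1}\to H^1}\le C|s|^2,
\end{equation}
and likewise for the cylinders. Restriction to $B$ is bounded on $H^1$, so the first claim follows.

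The resolvent is the Laplace transform of the wave kernel of $X$, which is the locally finite sum of $W$ over $\Gamma$. Along a line the metric is hyperbolic to infinite order. So for two points of the same line, $W$ differs from the wave kernel of the hyperbolic plane by a smooth function. The hyperbolic terms add up to the wave kernel of the cylinders, and subtracting them leaves (\ref{wsum}).

For $t<d_0$ we have $\calW=\calW_0$, which is flat at $t=0$. Splitting $\calW$ by a cutoff supported in $t<d_0$ gives the last claim.
\end{proof}

\section{Scattering theory}\label{scatt}

We recall some facts from \cite{GZ97}, where the metric on $Z$ is arbitrary. For $\re s>1$, $s\notin\frac12\bbZ$, and $(g_-,a)\in C^\infty(B)\oplus\bbC^{n_C}$, there is a generalized eigenfunction $u$, with $\Delta_Xu=s(1-s)u$, of the form
\[
u=w_{1-s}(r)g_-+w_s(r)g_+\ \text{ in the funnels},\qquad u=a_iy^s+b_iy^{1-s}+O(y^{-\infty})\ \text{ in }C_i.
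\]
The scattering operator is $S_X(s)(g_-,a)=(g_+,b)$. For the union $Y$ of the funnels, with Dirichlet conditions, it is $S_Y=-w_{1-s}(0)/w_s(0)$. The operator $S_X(S_Y\oplus1)^{-1}$ is of determinant class, and its determinant is denoted $\tau_X(s)$.

\begin{proposition}[{\cite[\S3]{GZ97}; see also \cite[\S3]{BJP}}]\label{gz}
There is a polynomial $p$ such that
\[
\tau_X(s)=e^{p(s)}\frac{P_X(1-s)}{P_X(s)}\frac{P_Y(s)}{P_Y(1-s)}.
\]
Here $P_X$ and $P_Y$ are entire of finite order, $P_X$ has divisor $\calR_X$, and the divisor of $P_Y$ consists, for each $j$, of double zeros at $-(2k+1)+2\pi im/\ell_j$, with $k\ge0$ and $m\in\bbZ$.
\end{proposition}

We now transfer $\tau_X$ to $B$. Let $\calU(s)=\calU(1-s)$ be the space of solutions of $\Delta u=s(1-s)u$ on $X_0$ which are smooth up to $B$ and grow at most polynomially in $y$ in the cusps. To $u\in\calU(s)$ we attach its cusp coefficients $a,b\in\bbC^{n_C}$ and the functions
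\[
h=N(s)u+\partial_ru,\qquad h^*=N(s)u-\partial_ru\qquad\text{on }B.
\]
Let $E_i(s)=\psi_iy^s-R_X(s)[\Delta,\psi_i]y^s$, where $\psi_i(y)$ is a cutoff supported in $C_i$ and equal to $1$ for large $y$.

\begin{lemma}\label{solve}
For $s$ outside a discrete set and $(h,a)\in C^\infty(B)\oplus\bbC^{n_C}$, the function
\begin{equation}\label{sol}
u=R_X(s)(h\delta_B)+\sum a_iE_i(s)
\end{equation}
restricts to an element of $\calU(s)$ with data $(h,a)$. For $\re s>1$ it is the only one.
\end{lemma}

\begin{proof}
Let $\re s>1$. In the funnels $u$ is square integrable, so $\partial_ru=-N(s)u$ on the outer side of $B$. The jump relation then gives $N(s)u+\partial_ru=h$ on the inner side. This identity and the form of $u$ in the cusps persist under meromorphic continuation. An element of $\calU(s)$ with $h=0$ and $a=0$ extends by $w_s$ to an $L^2$ eigenfunction on $X$, which must vanish if $\re s>1$.
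\end{proof}

Through (\ref{sol}) we regard $h^*$ and $b$ as functions of $(h,a)$. Thus
\[
h^*=2N(s)K_X(s)h+2N(s)\sum a_iE_i(s)|_B.
\]
For a multiplier $f=O(q)$ define operators on $L^2(B)\oplus\bbC^{n_C}$ by
\[
M^0(s,f)(h,a)=(h+fh^*,a),\qquad M^1(s,f)(h,a)=(h+fh^*,b).
\]
Since $fN(s)$ is trace class, they have determinants $D^0_X(s,f)$ and $D^1_X(s,f)$. These are meromorphic in $s$ and holomorphic for $\re s>1$. Note that
\begin{equation}\label{d0}
D_X^0(s,f)=\det\bigl(1+2fN(s)K_X(s)\bigr).
\end{equation}
We set $Q_X(s)=D^1_X(s,v(s))$ and $\phi_X(s)=D^1_X(s,0)$. If there are no cusps, then $D^1_X=D^0_X$ and $\phi_X=1$.

For $u\in\calU(s)$, the data $\tilde h,\tilde h^*,\tilde a,\tilde b$ relative to the parameter $1-s$ satisfy, by Lemma \ref{funnel},
\begin{equation}\label{flip}
(1-v)\tilde h=h+vh^*,\qquad(1-v)\tilde h^*=vh+h^*,\qquad\tilde a=b,\qquad\tilde b=a.
\end{equation}

\begin{proposition}\label{divisor}
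We have $Q_X(s)=\tau_X(s)\det(1-v(s))$. Thus $Q_X$ is meromorphic of finite order, and in $\re s>1$ its divisor is that of $P_X(1-s)$.
\end{proposition}

\begin{proof}
Take $s$ generic with $\re s>1$, and let $I=(N(s)-N(1-s))w_{1-s}(0)$, which is nonzero on every Fourier mode. For the generalized eigenfunction above, $h=Ig_-$ and $\tilde h=IS_Y^{-1}g_+$. By (\ref{flip}),
\[
(IS_Y^{-1}\oplus1)\,S_X=((1-v)^{-1}\oplus1)\,M^1(s,v)\,(I\oplus1).
\]
Compress this to the span of $\bbC^{n_C}$ and the modes $|\xi|\le T$, which every multiplier preserves. Taking determinants and letting $T\to\infty$ gives the formula.

The entire function $\det(1-v)=\prod_\xi(1-\cos\pi s/\cosh\pi\xi)$ has order at most two. Its divisor consists, for each $j$, of double zeros on $2\bbZ+(2\pi i/\ell_j)\bbZ$. In $\re s>1$ these cancel the zeros of $P_Y(1-s)$, while $P_X(s)$ and $P_Y(s)$ do not vanish there.
\end{proof}

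Write $f*g=(f+g)/(1+fg)$, so that $\tanh\psi*\tanh\psi'=\tanh(\psi+\psi')$.

\begin{proposition}\label{fe}
Let $f=O(q)$ and $\eps\in\{0,1\}$. Wherever $1+fv(s)$ is invertible,
\[
D_X^\eps(1-s,f)\,Q_X(s)=\det(1+fv)\,D_X^{1-\eps}(s,f*v).
\]
\end{proposition}

\begin{proof}
By continuation we may take $s$ generic with $\re s<0$. Let $V=(1-v)^{-1}\oplus1$, and let $u$ be given by (\ref{sol}). By (\ref{flip}), $VM^1(s,v)(h,a)=(\tilde h,\tilde a)$. By uniqueness in Lemma \ref{solve}, $u$ is also the solution (\ref{sol}) with parameter $1-s$ and data $(\tilde h,\tilde a)$. Since
\[
(1-v)(\tilde h+f\tilde h^*)=(1+fv)h+(f+v)h^*,
\]
we obtain
\[
V^{-1}M^\eps(1-s,f)VM^1(s,v)=((1+fv)\oplus1)\,M^{1-\eps}(s,f*v).
\]
Now take determinants.
\end{proof}

Taking $\eps=1$ with $f=0$, and then with $f=v(1-s)=-v(s)$, gives
\begin{equation}\label{special.fe}
\phi_X(1-s)Q_X(s)=D_X^0(s,v),\qquad Q_X(1-s)Q_X(s)=\det(1-v^2).
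\end{equation}
As $D^0_X(s,v(s))=1$ at $s=3/2$, the function $\phi_X$ is not identically zero.

\section{Determinants with a boundary multiplier}\label{det}

The goal of this section is the following result.

\begin{theorem}\label{traces}
Assume condition (a) of Theorem \ref{main}. For every real, even Schwartz function $p$, every $n\ge1$, and $\re s\ge2$,
\[
\tr\bigl[(p(\xi)K_X(s))^n\bigr]=\tr\bigl[(p(\xi)K_{X'}(s))^n\bigr].
\]
\end{theorem}

The proof exploits the vanishing of $v(s)$ at the half-integers. (The values of the scattering determinant at these points were studied by Guillarmou \cite{Gu}.) Call a holomorphic function $H$ on a right half-plane \emph{tame} if $\log|H(s)|\le C(\re s+|s|^{1/2})$ there. Sums, products and derivatives of tame functions are tame on smaller half-planes.

\begin{lemma}\label{tame}
For each $A$, the functions $D_X^\eps(\cdot,f)$ with $|f|\le Aq$ are uniformly tame.
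\end{lemma}

\begin{proof}
By Lemmas \ref{funnel} and \ref{wave}, the $j$-th singular value of $2fNK_X$ is at most $C|s|^3e^{-cj}$ for $\re s\ge2$, with $c>0$. The rest of $M^\eps-1$ has rank at most $2n_C$. Its norm is at most $C|s|^Ce^{C\re s}$ by (\ref{resbound}), since $b_i$ can be read off from the mean of $u$ on a fixed horocycle. Weyl's inequality gives $\log|D_X^\eps|\le C(\re s+\log^2|s|)$.
\end{proof}

\begin{lemma}\label{carlson}
Let $H(s,z)$ be holomorphic for $\re s>s_0$ and $|z-\frac12|<\frac1{10}$, and tame uniformly in $z$. Suppose that for all large integers $k$, $H(s,s-2k)=0$ for real $s$ near $2k+\frac12$. Then $H=0$.
\end{lemma}

\begin{proof}
Otherwise $H=(z-\frac12)^mH_1$ with $H_1(\cdot,\frac12)\not\equiv0$. This last function is tame, by Cauchy's estimate, and vanishes at $2k+\frac12$ for large $k$. Multiplied by $e^{-C(s+\sqrt s)}$ it is bounded in a half-plane. Its zeros violate the Blaschke condition, a contradiction.
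\end{proof}

\begin{proof}[Proof of Theorem \ref{traces}]
\emph{Step 1.} By Proposition \ref{divisor}, $F=Q_X/Q_{X'}$ has finite order and has no zeros or poles in some right half-plane. By Hadamard factorization, $\partial_sF/F$ is polynomially bounded in a smaller one. Put
\[
A(s,z)=D^1_X(s,q\cos\pi z),\qquad A'(s,z)=D^1_{X'}(s,q\cos\pi z),\qquad\partial=\partial_s+\partial_z.
\]
Since $A=FA'$ on each line $z=s-2k$, Lemma \ref{carlson} applies to
\[
A'\,\partial A-A\,\partial A'-(\partial_sF/F)AA'.
\]
This function therefore vanishes for $\re s$ large and all $z\in\bbC$. So $A/(FA')$ is a function of $s-z$. It is also even in $z$, hence constant, and it equals $1$ for $z=s$. Thus $A=FA'$, and $z=\frac12$ gives
\begin{equation}\label{phi}
\phi_X=F\phi_{X'}.
\end{equation}

\emph{Step 2.} From (\ref{phi}) and (\ref{special.fe}),
\[
F(s)F(1-s)=\frac{D^0_X(s,v)}{D^0_{X'}(s,v)}=\frac{\det_{L^2(B)}(1-v^2)}{\det_{L^2(B')}(1-v^2)}.
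\]
The middle term tends to $1$ as $s\to+\infty$, by (\ref{d0}) and Lemma \ref{wave}. The last term is periodic. Hence $F(s)F(1-s)=1$. Comparing zeros in the variable $\cos\pi s$, we see that $q$ has the same eigenvalues on $B$ and $B'$, with multiplicities.

\emph{Step 3.} Let $\mathcal B$ be the Banach space of real functions $\psi(q)$ such that $\psi(q)/q$ is continuous on $[0,1]$, with norm $\sup|\psi(q)/q|$. Call $\psi\in\mathcal B$ \emph{good} if $f=\tanh\psi$ satisfies
\[
D_X^\eps(s,f)=F(s)^\eps D_{X'}^\eps(s,f),\qquad\eps=0,1,
\]
for $\re s$ large, and hence for all $s$. The good functions form a closed set, which contains $0$ by (\ref{phi}).

Suppose that $\psi$ is good. By Step 2, $\det(1+fv)$ is the same for both surfaces. It is nonzero for real $s$. Proposition \ref{fe} and $F(s)F(1-s)=1$ now show that
\[
\phi_{X'}(s)^\eps D_X^\eps(s,f*\lambda q)-\phi_X(s)^\eps D_{X'}^\eps(s,f*\lambda q),\qquad\eps=0,1,
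\]
vanishes when $s$ is real and $\lambda=\cos\pi s$. This expression is holomorphic in $|\lambda|<1$ and uniformly tame for $|\lambda|\le\frac12$. By Lemma \ref{carlson}, with $\lambda=\cos\pi z$, it vanishes identically. So $\psi+\artanh(\lambda q)$ is good for $-1<\lambda<1$.

\emph{Step 4.} It follows that the closed additive subgroup $\mathcal A\subset\mathcal B$ generated by the functions $\artanh(\lambda q)$ consists of good functions. Suppose that $\mathcal A$ contains $\bbR q^{2j+1}$ for $j<m$. Then it contains
\[
k\sum_{j\ge m}\frac{(\lambda q)^{2j+1}}{2j+1},\qquad k\in\bbZ.
\]
Letting $k\to\infty$ with $k\lambda^{2m+1}$ fixed, we find that it contains $\bbR q^{2m+1}$. By induction and Weierstrass's theorem, $\mathcal A=\mathcal B$.

For $s>1$, $p$ compactly supported, and small real $z$, we may therefore take $f=zp/(2N(s))$ in (\ref{d0}). This gives $\det(1+zpK_X)=\det(1+zpK_{X'})$, and hence the equality of traces. The general case follows by approximating $p$ and continuing in $s$.
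\end{proof}

\section{A trace formula for chains of chords}\label{trace}

A \emph{chain} is a finite sequence of chords $\sigma_j$, with labels of the form $(\eta_{j-1},\eta_j,\kappa_j)$, together with real numbers $u_j$ called \emph{jumps}. We require that if $\sigma_j$ ends at $\theta$, then $\sigma_{j+1}$ starts at $\theta+u_j$. A chain with zero jumps is a billiard path. A \emph{closed chain} in $X$ is defined in the same way, with $j\in\bbZ/n\bbZ$ and $n\ge3$.

The \emph{record} of a chain is the list of its labels and jumps. A chain is determined by its record and any one of its chords. We write $X^\pm$ for the disjoint union of $X$ and the oppositely oriented surface. Reversing the orientation changes the signs of slopes and jumps.

Closed chains arise from a variational problem. Let $c$ be a $\Gamma$-conjugacy class of tuples $(\beta_0,\dots,\beta_n;\gamma)$, where the $\beta_j$ are lines, $\beta_{j-1}\ne\beta_j$, and $\gamma\in\Gamma$ takes $\beta_0$ to $\beta_n$. For $u\in\bbR^n$ and $\theta_j\in\beta_j$ put
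\[
\Phi_c(\theta;u)=\sum_{j=1}^nd(\theta_{j-1}+u_{j-1},\theta_j),\qquad\theta_0=\gamma^{-1}\theta_n,\quad u_0=u_n.
\]
By Lemma \ref{chords}, $\Phi_c(\cdot\,;u)$ is proper and its only critical point is a nondegenerate minimum. A point is critical exactly when consecutive slopes agree. So closed chains correspond bijectively to pairs $(c,u)$. Let $L_c(u)$ be the minimum value, and define the \emph{weight}
\[
A_c(u)=\bigl(J_1\cdots J_n\det\Hess_\theta\Phi_c\bigr)^{-1/2}>0,
\]
evaluated at the minimum. The weight depends only on the slopes and on the curvature along the chords. For bounded $u$, only finitely many $L_c(u)$ lie below a given bound.

\begin{proposition}\label{records}
Assume condition (a) of Theorem \ref{main}. The closed chains with any given record have the same total weight in $X^\pm$ as in $X'^\pm$.
\end{proposition}

\begin{proof}
We compute singularities of a trace, in the manner of Duistermaat and Guillemin \cite{DG}. Let
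\[
\Theta_X(t;u)=\int_{B^n}\int_{t_1+\dots+t_n=t}\ \prod_{j=1}^n\calW(t_j;\theta_{j-1}+u_{j-1},\theta_j),
\]
with indices modulo $n$. This is a distribution in $t$ depending continuously on $u$. Let $p_j(\xi)=\int\varphi_j(u)e^{iu\xi}du$ with $\varphi_j\in C_0^\infty(\bbR)$ real and even. Then $\tr(p_1K_X\cdots p_nK_X)$ is the Laplace transform of $\int\Theta_X(t;u)\prod\varphi_j(u_j)\,du$. Polarizing Theorem \ref{traces} and inverting the Laplace transform, we obtain
\begin{equation}\label{symm}
\sum_w\Theta_X(t;wu)=\sum_w\Theta_{X'}(t;wu)
\end{equation}
for every $u$, where $w$ runs over the signed permutation matrices.

Insert (\ref{wsum}) into $\Theta_X$. Terms with a factor $\calW_0$ are smooth in $t$. The remaining term unfolds into a locally finite sum over the classes $c$. Use (\ref{hadamard}) and substitute $t_j=d(\theta_{j-1}+u_{j-1},\theta_j)+\rho_j^2$. The term for $c$ becomes the push-forward of a smooth density on $\bbR^{2n}$ under
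\[
(\theta,\rho)\mapsto\Phi_c(\theta;u)+|\rho|^2.
\]
This function is proper, and its only critical point is a nondegenerate minimum. By the Morse lemma the push-forward equals $(t-L_c(u))_+^{n-1}$ times a smooth function whose value at $L_c(u)$ is $C_nA_c(u)$, with $C_n>0$ universal. Comparing the jumps of $\partial_t^{n-1}$ in (\ref{symm}), we find that the measure
\begin{equation}\label{measure}
\sum_{w,c}A_c(wu)\,\delta_{L_c(wu)}
\end{equation}
is the same for $X$ and $X'$, for every $u$.

This remains true if the value of $L_c\circ w$ in (\ref{measure}) is replaced by its $2$-jet at $u$. Indeed, the set where two of these countably many smooth functions agree has nowhere dense boundary. So for a dense set of $u$, equal values imply equal jets, and the claim holds there. It holds everywhere by continuity and local finiteness.

The jet contains the record. By first variation, $\partial L_c/\partial u_j=-\eta_j$. Further, $L_c(u)$ is the minimum of $\sum\delta_j(x_j,\theta_j)$ under the linear constraints $x_{j+1}-\theta_j=u_j$, where $\delta_j$ is the distance on $\beta_{j-1}\times\beta_j$. Hence the inverse of $\Hess L_c$ is the quadratic form
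\[
z\mapsto\sum_j\bigl\langle(\Hess\delta_j)^{-1}(z_{j-1},-z_j),(z_{j-1},-z_j)\bigr\rangle.
\]
Its off-diagonal entries are $\kappa_j>0$ in the positions $\{j-1,j\}$, and zero elsewhere.

Given a record, consider the mass at $u$ of the jets with this gradient and these off-diagonal entries. A matrix $w$ can contribute only if it preserves the pattern of positive entries. It must then be plus or minus a dihedral permutation. Such matrices form a group of order $4n$. The cyclic shift and $(u_j)\mapsto(-u_{-j})$ generate a subgroup of order $2n$ which permutes the pairs $(L_c,A_c)$, because closed chains can be relabeled and traversed backwards. The matrix $-1$ turns these pairs into those of the oppositely oriented surface. The mass is therefore $2n$ times the total weight in $X^\pm$.
\end{proof}

\section{Isoresonant rigidity for negatively curved surfaces}\label{rigid}

We now prove Theorem \ref{main}. Say that a chord $\sigma'$ \emph{follows} a chord $\sigma$, possibly of another surface, if every chain starting with $\sigma$ has a \emph{copy} starting with $\sigma'$, that is, a chain with the same record. The copy is unique, and each of its chords follows the corresponding chord of the original. The relation is unchanged by passing to universal covers.

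\begin{proposition}\label{follow}
Let $X$ and $X'$ be any admissible surfaces. If a chord $\sigma'$ of $\Omega'$ follows a chord $\sigma$ of $\Omega$, then an orientation-preserving isometry $\Omega\to\Omega'$ takes $\sigma$ to $\sigma'$.
\end{proposition}

The proof occupies the last part of this section. We first derive the main results from it.

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (b) implies (a). That (c) implies (b) is the usual transplantation \cite{Berard92}. Functions on $X$ are $\Gamma_0$-equivariant maps $\tilde X\to\bbC[\Gamma\backslash\Gamma_0]$. An isomorphism of representations thus gives a linear bijection of functions which preserves $C_0^\infty$, $C^\infty$ and $L^2$ and intertwines the Laplacians. It therefore intertwines the continued resolvents.

Assume (a), and fix a chord $\sigma$ of $X$. By Lemma \ref{chords}, any chain can be continued so as to end with any prescribed chord, both in $X$ and in $\Omega$. For a chain $P$ from $\sigma$ to $\sigma$ with at least three jumps, let $\calS(P)$ be the set of last chords of the copies of $P$ in $X^\pm\sqcup X'^\pm$. It is finite by Lemma \ref{chords}. Choose $P$ so that $\calS(P)$ has the fewest elements.

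Every $\sigma'\in\calS(P)$ follows $\sigma$. For otherwise some chain $P_1$ starting with $\sigma$ has no copy starting with $\sigma'$, and we may extend $P_1$ to end with $\sigma$. Every other element of $\calS(P)$ starts at most one copy of $P_1$. So the concatenation $PP_1$ has $|\calS(PP_1)|<|\calS(P)|$, a contradiction.

The chain $P$ defines a closed chain in $X$. By Proposition \ref{records} it has a copy in $X'^\pm$, so some chord of $X'^\pm$ follows $\sigma$. By Proposition \ref{follow}, $\Omega$ and $\Omega'$ are isometric. Isometries of the cores extend over the funnels, so we may assume that $\tilde X'=\tilde X$, $\Omega'=\Omega$, and $\Gamma,\Gamma'\subset\Gamma_0=\Isom(\Omega)$. The group $\Gamma_0$ acts freely on the chords of $\Omega^\pm$ and preserves their labels. By Lemma \ref{chords}, $\Gamma$ and $\Gamma'$ have finite index in it.

It remains to compare the permutation characters. Both vanish on orientation-reversing elements, so let $\gamma\in\Gamma_0$ preserve orientation. Lift $P$ to a chain in $\Omega$ starting with $\tilde\sigma$, and continue it to a chain $\tilde P$ ending with $\gamma\tilde\sigma$. Its record is that of a closed chain, since the first and last labels agree.

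In any copy of $\tilde P$ in $X^\pm$, the chord which ends the copy of $P$ follows $\sigma$. By Proposition \ref{follow}, the copies are therefore exactly the projections of the chains $g\tilde P$, one for each $\Gamma g\in\Gamma\backslash\Gamma_0$. Such a copy closes up if and only if $\Gamma g\gamma=\Gamma g$, and its weight depends only on $\tilde P$. The same holds for $X'$. By Proposition \ref{records}, $\gamma$ has as many fixed points on $\Gamma\backslash\Gamma_0$ as on $\Gamma'\backslash\Gamma_0$. This proves (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
Let $m=[\Gamma_0:\Gamma]$. The orbifold $\Gamma_0\backslash\Omega$ has Euler characteristic $\chi/m<0$. A negative Euler characteristic of a $2$-orbifold is at most $-1/84$, so $m\le84|\chi|$. Thus $\Gamma_0$ is generated by at most $1+85|\chi|$ elements, and the number of its subgroups of index $m$ is bounded in terms of $\chi$. If $\Gamma$ is normal, it acts trivially on $\bbC[\Gamma\backslash\Gamma_0]\cong\bbC[\Gamma'\backslash\Gamma_0]$. Then $\Gamma\subset\Gamma'$, and the indices are equal.
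\end{proof}

\subsection{Matchings}
A \emph{matching} at a line $\beta$ of $\Omega$ consists of a line $\beta^m$ of $\Omega'$ and a map $m:\beta\times(-1,1)\to\beta^m\times(-1,1)$ with two properties. First, in oriented arclength coordinates,
\[
m(\theta,\eta)=(\theta+k(\eta),\eta)
\]
with $k$ continuous. Second, $m$ takes the initial vector of every chord to the initial vector of a chord that follows it.

Let $\alpha\ne\beta$ be another line. By connectedness there is a single line $\alpha^m$ such that $m$ takes the initial vector of $\sigma(\beta,\alpha;\eta,\eta')$ to that of $\sigma(\beta^m,\alpha^m;\eta,\eta')$ for all slopes. In particular,
\begin{equation}\label{unique}
\text{$m$ is determined by $\beta^m$ and any one of the lines $\alpha^m$, $\alpha\ne\beta$.}
\end{equation}

Matchings can be constructed as follows. Let $\sigma_\eta$ and $\sigma'_\eta$, $-1<\eta<1$, be continuous families of chords with terminal slope $\eta$, such that $\sigma'_\eta$ follows $\sigma_\eta$. Consider the map which commutes with translations along the terminal lines and takes the terminal vector of $\sigma_\eta$ to that of $\sigma'_\eta$. It is a matching, since every chord with initial slope $\eta$ on the terminal line continues $\sigma_\eta$ after a jump.

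\begin{lemma}[Transport]\label{transport}
Let $m$ be a matching at $\beta$, and let $\alpha\ne\beta$. There is a matching $T_\alpha m$ at $\alpha$ which takes the terminal vector of $\sigma(\beta,\alpha;\eta,\eta')$ to that of $\sigma(\beta^m,\alpha^m;\eta,\eta')$ for all $\eta,\eta'$. We have $\beta^{T_\alpha m}=\beta^m$ and $T_\beta T_\alpha m=m$. The function $k$ of every matching is even.
\end{lemma}

\begin{proof}
For fixed $\eta$, the construction above gives a matching $m_\eta$ from $\alpha$ to $\alpha^m$, which depends continuously on $\eta$. Hence the line $\beta^{m_\eta}$ is constant, and by (\ref{unique}) so is $m_\eta$. Call it $T_\alpha m$.

The reverse of $\sigma(\beta,\alpha;\eta,\eta')$ is $\sigma(\alpha,\beta;-\eta',-\eta)$. For $\eta=\eta'=0$, the terminal vector of the first is the initial vector of the second. This gives $\beta^{T_\alpha m}=\beta^m$. For general slopes, these two vectors have the same base point and opposite slopes, and so do their images under $T_\alpha m$. Thus the function $k$ of $T_\alpha m$ is even. Finally $T_\beta T_\alpha m=m$ by (\ref{unique}), so the same holds for $m$.
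\end{proof}

\subsection{Boundary maps}
The double of $X_0$ along $B$ is a smooth surface, because the metric is hyperbolic to infinite order at $B$. It is complete, of finite area, with pinched negative curvature. Its universal cover $\tilde D$ is tiled by the images of $\Omega$ under the group generated by the reflections $R_\beta$ in the lines. We call the images of the lines \emph{walls}.

Let $S$ be the circle at infinity of $\tilde D$, and let $I_\beta\subset S$ be the open arc separated from $\Omega$ by $\beta$. These arcs have disjoint closures. The complement $\Lambda$ of their union is the limit set of $\Gamma$, a Cantor set.

We identify an oriented geodesic with its pair of endpoints $(x,y)$. On the geodesics crossing a line, the Liouville measure is $\mu=d\theta\,d\eta$. The curvature has bounded gradient, so two theorems of Hopf \cite{Hopf39,Hopf40} apply. The first is that the geodesic flow of the double is ergodic. Hence almost every geodesic crosses a wall. The second is that the stable and unstable foliations are $C^1$. Hence $S$ has a $C^1$ structure in which
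\begin{equation}\label{density}
\mu=\omega(x,y)\,dx\,dy,\qquad\text{with $\omega$ continuous and positive for $x\ne y$.}
\end{equation}

\begin{lemma}\label{boundary}
Let $m$ be a matching at $\beta$, regarded as a map of the geodesics entering $\Omega$ through $\beta$. There is an orientation-preserving homeomorphism $\Psi_m:S\to S'$ such that $m=\Psi_m\times\Psi_m$ and $\Psi_mR_\beta=R_{\beta^m}\Psi_m$. It takes each $I_\alpha$ onto $I_{\alpha^m}$, and $\Lambda$ onto $\Lambda'$. For $\alpha\ne\beta$ it agrees with $\Psi_{T_\alpha m}$ on $I_\alpha$.
\end{lemma}

\begin{proof}
For $y\notin\bar I_\beta$, let $\theta_y(\eta)$ be the unique point of $\beta$ from which the ray to $y$ has slope $\eta$. For fixed $\eta$, this is a homeomorphism of $S\setminus\bar I_\beta$ onto $\beta$. Define $\Psi_m$ on this arc by requiring that
\begin{equation}\label{leaf}
\theta'_{\Psi_my}(\eta)=\theta_y(\eta)+k(\eta)
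\end{equation}
for $\eta=0$. We claim that (\ref{leaf}) then holds for all $\eta$.

Suppose that infinitely many walls separate $y$ from $\beta$. A ray from $\beta$ to $y$ folds to an infinite billiard path in $\Omega$, and the sequence of lines that it meets does not depend on $\eta$. By repeated transport, the same is true of its copy. So the rays $m(\theta_y(\eta),\eta)$ all cross the same infinite sequence of walls, and they have the same endpoint. This proves (\ref{leaf}) for such $y$. These $y$ are dense, since $\Lambda$ is nowhere dense, and the claim follows by continuity.

Extend $\Psi_m$ to $S$ by $\Psi_mR_\beta=R_{\beta^m}\Psi_m$. The backward endpoint of $(\theta,\eta)$ is the reflection of the forward endpoint of $(\theta,-\eta)$. Since $k$ is even, $m=\Psi_m\times\Psi_m$.

By the definition of $\alpha^m$, $\Psi_m(I_\alpha)=I_{\alpha^m}$. These arcs have dense union in $S'$, so they include every component of $S'\setminus\Lambda'$. Hence $\Psi_m(\Lambda)=\Lambda'$.

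Finally, let $y\in I_\alpha$. A ray from $\beta$ to $y$ leaves $\Omega$ with some terminal vector. The same vector, used as an initial vector on $\alpha$, points to $R_\alpha y$. By Lemma \ref{transport}, $\Psi_my=R_{\alpha^m}\Psi_{T_\alpha m}R_\alpha y=\Psi_{T_\alpha m}y$.
\end{proof}

The main point is that transport has no monodromy.

\begin{lemma}\label{monodromy}
For every matching $m$ at $\beta$ and every $\alpha\ne\beta$, we have $\Psi_{T_\alpha m}=\Psi_m$ on all of $S$.
\end{lemma}

\begin{proof}
Write $\Psi=\Psi_m$, $\Psi_\alpha=\Psi_{T_\alpha m}$ and $O=S\setminus\bar I_\beta$. Let $e_0,e_1$ be the first and last endpoints of $I_\beta$. For $x\in O$ and $y\ne x$ set
\[
\varrho(x,y)=\int_{e_0}^y\omega(x,z)\,dz\Big/\int_{e_0}^{e_1}\omega(x,z)\,dz,
\]
with oriented integrals in $S\setminus\{x\}$. This function is continuous, and strictly increasing in $y$. Define $\varrho'$ in the same way from $\beta^m$.

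A matching preserves $d\theta\,d\eta$. So $\Psi_\alpha\times\Psi_\alpha$ preserves the Liouville measure on $I_\alpha\times(S\setminus\bar I_\alpha)$. Take the ratio of the measures of two rectangles with a common first factor, and shrink that factor to a point. Since $\Psi_\alpha=\Psi$ on $I_\alpha$ and $\Psi_\alpha(I_\beta)=I_{\beta^m}$, (\ref{density}) gives
\begin{equation}\label{affine}
\varrho'(\Psi x,\Psi_\alpha y)=\varrho(x,y),\qquad x\in I_\alpha,\quad y\notin I_\alpha.
\end{equation}

Fix $\zeta\in\Lambda\cap O$. For $x\in O\setminus\{\zeta\}$, let $g(x)$ be the solution $y'$ of $\varrho'(\Psi x,y')=\varrho(x,\zeta)$, and put $g(x)=\Psi x$ if there is none. By the continuity and strict monotonicity of $\varrho'$, the map $g$ is continuous. By (\ref{affine}) it equals $\Psi_\alpha\zeta\in\Lambda'$ on $I_\alpha$. These arcs are dense, so $g$ takes all its values in $\Lambda'$, which is totally disconnected. Therefore $g$ is constant on each of the two components of $O\setminus\{\zeta\}$.

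Now let $\alpha_1$ be a line different from $\alpha$ and $\beta$. Choose for $\zeta$ the endpoint of $I_{\alpha_1}$ which leaves $I_\alpha$ and $I_{\alpha_1}$ in the same component. Then $\Psi_\alpha\zeta=\Psi_{\alpha_1}\zeta=\Psi\zeta$, and so $\alpha_1^{T_\alpha m}=\alpha_1^m$. Thus transport does not change the correspondence between lines. By (\ref{unique}), $T_{\alpha_1}T_\alpha m=T_{\alpha_1}m$, and Lemma \ref{boundary} gives $\Psi_\alpha=\Psi$ on $I_{\alpha_1}$. The same holds on $I_\alpha$, and on $I_\beta$ because $T_\beta T_\alpha m=m$. The lemma follows by density.
\end{proof}

The next lemma is Otal's argument for marked length spectrum rigidity \cite{Otal}; see also \cite{Croke} and, for finite area, \cite{Cao}. We reproduce it to show that compactness is not needed.

\begin{lemma}[Otal]\label{otal}
Let $\Psi:S\to S'$ be an orientation-preserving homeomorphism such that $\Psi\times\Psi$ takes $\mu$ to $\mu'$. Suppose that $\Psi$ conjugates $\Pi$ to $\Pi'$, where $\Pi\backslash\tilde D$ and $\Pi'\backslash\tilde D'$ are oriented surfaces of finite area. Then $\Psi$ is the boundary map of an isometry $\tilde D\to\tilde D'$.
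\end{lemma}

\begin{proof}
For a unit tangent vector $e$ and $0<\vartheta<\pi$, consider the geodesics tangent to $e$ and to its rotation by $\vartheta$. Their images cross at some angle $\vartheta'(e,\vartheta)$. Let $H(\vartheta)$ be the mean of this angle over the unit tangent bundle of $\Pi\backslash\tilde D$. Then $H(\pi-\vartheta)=\pi-H(\vartheta)$.

The images of three concurrent geodesics bound a triangle with angle sum at most $\pi$. Hence
\[
H(\vartheta_1)+H(\vartheta_2)\le H(\vartheta_1+\vartheta_2),
\]
with equality only if all the triangles involved reduce to points. In particular, $H$ extends to an increasing homeomorphism of $[0,\pi]$.

On pairs of crossing geodesics, $\mu\times\mu=\sin\vartheta\,d\vartheta\,de$. This measure has finite mass modulo $\Pi$ and is preserved by $\Psi$. For convex $\varphi$, Jensen's inequality therefore gives
\[
\int_0^\pi\varphi(H(\vartheta))\sin\vartheta\,d\vartheta\le\int_0^\pi\varphi(\vartheta)\sin\vartheta\,d\vartheta.
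\]
If $H$ is not the identity, then by symmetry $H(\vartheta)<\vartheta$ on an interval $(c,c')$ with $H(c)=c$. For small $\vartheta>0$ we get $H(\vartheta)\le H(c+\vartheta)-c<\vartheta$. So $H(\vartheta)<\vartheta$ on an interval $(0,b)$ with $H(b)=b$, and $\varphi=(b-\vartheta)_+$ violates the inequality.

Thus $H$ is the identity, and the geodesics through a point $z$ go to geodesics through a point $f(z)$. The same applies to $\Psi^{-1}$. So $f$ is a homeomorphism taking each geodesic to its image under $\Psi\times\Psi$. By Crofton's formula, the length of a segment is a fixed multiple of the measure of the geodesics crossing it. Hence $f$ is an isometry.
\end{proof}

\begin{proof}[Proof of Proposition \ref{follow}]
Let $\sigma$ end on $\beta_0$ with slope $\eta_0$, and choose $\beta\ne\beta_0$. Each chord $\sigma_\eta=\sigma(\beta_0,\beta;\eta_0,\eta)$ continues $\sigma$ after a jump. The copies $\sigma'_\eta$ which continue $\sigma'$ depend continuously on $\eta$. These two families define a matching $m$ at $\beta$. Put $\Psi=\Psi_m$.

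By Lemmas \ref{boundary} and \ref{monodromy}, for every line $\alpha$ the map $\Psi$ conjugates $R_\alpha$ to $R_{\alpha^m}$ and preserves the Liouville measure on the geodesics crossing $\alpha$. It thus matches the walls of $\tilde D$ with those of $\tilde D'$, and preserves the measure on the geodesics crossing any wall. These have full measure, so $\Psi\times\Psi$ takes $\mu$ to $\mu'$.

For $\gamma\in\Gamma$, the map $\Psi$ is the boundary map of a matching at $\gamma\beta$. So $\Psi\gamma$ is the boundary map of a matching at $\beta$. Modulo $\Gamma'$ there are only finitely many of these, by (\ref{unique}) and the last statement of Lemma \ref{chords}. Hence $\Psi$ conjugates a subgroup $\Gamma_1\subset\Gamma$ of finite index to a subgroup $\Gamma_1'\subset\Gamma'$. The group $\Gamma_1'$ has finitely many orbits on lines, each with nontrivial stabilizer. So $\Gamma'_1\backslash\partial\Omega'$ is compact, and $\Gamma_1'$ has finite index in $\Gamma'$.

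The orientation-preserving part of the group generated by $\Gamma_1$ and the $R_\alpha$ is the fundamental group of the double of $\Gamma_1\backslash\Omega$. The map $\Psi$ conjugates it to the corresponding group for $\Gamma_1'$. By Lemma \ref{otal}, $\Psi$ extends to an orientation-preserving isometry, which takes $\Omega$ to $\Omega'$ and induces $m$. It takes $\sigma_\eta$ to $\sigma'_\eta$, and since it preserves jumps and slopes, it takes $\sigma$ to $\sigma'$.
\end{proof}

\appendix
\section{A calculation in the funnel}\label{special}

\begin{proof}[Proof of Lemma \ref{funnel}]
The radial equation is
\[
\partial_r^2w+\tanh r\,\partial_rw-\xi^2(\cosh r)^{-2}w=s(s-1)w.
\]
With $z_\pm=(s\pm i\xi)/2$, expansion in powers of $1/\cosh r$ gives
\[
w_s(r)=(\cosh r)^{-s}\,{}_2F_1\bigl(z_+,z_-;s+\tfrac12;\cosh^{-2}r\bigr).
\]
By Gauss's connection formula, as $r\downarrow0$,
\[
\frac{w_s(r)}{\sqrt\pi\,\Gamma(s+\frac12)}=\frac1{\Gamma(z_++\frac12)\Gamma(z_-+\frac12)}-\frac{2r}{\Gamma(z_+)\Gamma(z_-)}+O(r^2).
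\]
Therefore
\[
N(s)=2\,\frac{\Gamma(z_++\frac12)\Gamma(z_-+\frac12)}{\Gamma(z_+)\Gamma(z_-)}.
\]
This is positive for $s>0$, and Stirling's formula gives the bound. By the reflection formula,
\[
\frac{N(1-s)}{N(s)}=\cot\pi z_+\,\cot\pi z_-=\frac{\cosh\pi\xi+\cos\pi s}{\cosh\pi\xi-\cos\pi s}.\qedhere
\]
\end{proof}

\end{document}
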